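\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Field}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\SFH}{\mathrm{SFH}}
\newcommand{\HFa}{\widehat{\mathrm{HF}}}
\newcommand{\HFLa}{\widehat{\mathrm{HFL}}}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}

\title{An axiomatic characterization of link Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that link Floer homology over $\Z/2\Z$ is determined by five
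formal properties of sutured Floer homology. The same is true of $\HFa$
of a rational homology sphere.
\end{abstract}

\maketitle

\section{Introduction}

Link Floer homology, introduced by Ozsv\'ath and Szab\'o in~\cite{Links},
is a multi-graded vector space whose Euler characteristic records the
multi-variable Alexander polynomial. It is defined by counting
holomorphic disks, but it is often used only through a short list of
formal properties. In~\cite{Survey}, Ozsv\'ath and Szab\'o asked whether
Heegaard Floer homology can be characterized by such a list. They
observed that a natural transformation between two theories with surgery
exact triangles is an isomorphism as soon as it is one for $S^3$. The
difficulty is that the formal properties do not supply a transformation.
In this paper we prove a characterization of link Floer homology, and of
$\HFa$ of rational homology spheres, by axioms for sutured manifolds. The
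axioms refer to no chain complexes and no Heegaard diagrams.

Specifically, let $\Field=\Z/2\Z$. By a sutured manifold $M$ we mean a
connected, balanced one~\cite{Sutured}; the sutures divide $\partial M$
into $R_+$ and $R_-$. Let $J(M)$ be the set of homotopy classes of
nowhere vanishing vector fields with the standard boundary values. The
group $\Z$ acts on $J(M)$, and the orbits are the relative $\SpinC$
structures. The action on the orbit $\s$ is free exactly when $c_1(\s)$
vanishes on $H_2(M)$. In that case we call $\s$ {\em torsion}.

A {\em cobordism} $W$ from $M$ to $M'$ will always be the trace of
surgery on a framed link, possibly empty, in the interior of $M$, taken
up to diffeomorphism relative to its boundary. $\SpinC$ structures on $W$
are relative to $\partial M\times[0,1]$. Such a structure $\ft$ {\em
relates} $j\in J(M)$ to $j'\in J(M')$ if it is represented by an
almost-complex structure whose complex tangencies at the two ends are
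orthogonal to $j$ and $j'$. When both ends of $\ft$ are torsion, this
relation is a $\Z$-equivariant bijection between them.

\begin{defn}
\label{def:Functor}
A {\em sutured Floer functor} $\cF$ assigns to each sutured manifold a
finite-dimensional $\Field$-vector space
$$\cF(M)=\bigoplus_{\s}\cF(M,\s)=\bigoplus_{j\in J(M)}\cF_j(M),$$
and to each cobordism maps
$\cF(W,\ft)\colon\cF(M,\ft|_M)\to\cF(M',\ft|_{M'})$, all but finitely
many of which vanish, subject to the following axioms.
\begin{enumerate}
\item[(A1)] {\em Functoriality.} The product cobordism induces the
identity, and $\cF(W_2,\ft_2)\circ\cF(W_1,\ft_1)$ is the sum of the maps
$\cF(W_1\cup W_2,\ft)$ over all $\ft$ restricting to $\ft_1$ and $\ft_2$.
\item[(A2)] {\em Grading.} $\cF(W,\ft)$ carries $\cF_j(M)$ into the sum
of those $\cF_{j'}(M')$ for which $\ft$ relates $j$ to $j'$.
\item[(A3)] {\em Exactness.} For a knot in $M$ with framing $f$, the
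three surgery cobordisms induce, after summing over $\ft$, an exact
triangle
$$\cF(M)\longrightarrow\cF(M_f)\longrightarrow\cF(M_{f+1})
\longrightarrow\cF(M).$$
\item[(A4)] {\em Blow-up.} $\cF(W\#\CPbar,\ft\#\mathfrak e)=\cF(W,\ft)$
if $c_1(\mathfrak e)$ is $\pm1$ on the exceptional sphere.
\item[(A5)] {\em Normalization.} For the ball with one suture, $\cF$ is a
copy of $\Field$ in the degree of the vertical vector field. If $M^+$ is
obtained from $M$ by attaching a product one-handle, then
$\cF(M^+)\cong\cF(M)$, compatibly with the inclusion $J(M)\to J(M^+)$. If
$R_+$ or $R_-$ is compressible, then $\cF(M)=0$.
\end{enumerate}
\end{defn}

Juh\'asz's sutured Floer homology $\SFH$ is such a functor; see
Subsection~\ref{subsec:Gradings}. For a link $L$ in a closed
three-manifold $Y$, let $Y(L)$ be its exterior, with two meridional
sutures on each boundary torus. Let $Y(1)$ be the complement of a ball,
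with one suture.

\begin{theorem}
\label{thm:Links}
Let $\cF$ be a sutured Floer functor, $Y$ a rational homology
three-sphere, and $L\subset Y$ a link. There are isomorphisms
$$\cF(Y(L))\cong\HFLa(Y,L)\qquad\text{and}\qquad\cF(Y(1))\cong\HFa(Y).$$
They respect the splittings by $\SpinC$ structures (for a link in $S^3$,
the Alexander multi-grading) and the homological gradings of the
summands.
\end{theorem}

This is a special case of the following statement.

\begin{theorem}
\label{thm:Main}
Let $M$ be a sutured manifold for which $H_2(\partial M)\to H_2(M)$ is
onto, and for which $\chi(R_+\cap C)=\chi(R_-\cap C)$ on each component
$C$ of $\partial M$. Then for every sutured Floer functor $\cF$ and every
$j\in J(M)$,
$$\cF_j(M)\cong\SFH_j(M).$$
\end{theorem}

The first hypothesis holds for every submanifold of a rational homology
sphere. The second is automatic when $\partial M$ is connected.

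The closest earlier results are due to Li and Ye, and to Baldwin, Li and
Ye. In~\cite{LiYeEuler}, a sutured theory is built from any Floer theory
for closed three-manifolds satisfying a related list of axioms, and its
graded {\em Euler characteristic} is shown to be independent of the
theory. In~\cite{BLY}, formal arguments show that the number of
generators of an admissible Heegaard diagram is an {\em upper bound} for
the dimension of sutured instanton or monopole homology.
Theorem~\ref{thm:Main} determines the groups themselves. The known
isomorphism between $\SFH$ and sutured monopole homology~\cite{Lekili} is
of a different nature: it rests on analytic comparisons such as those
of~\cite{CGH} and~\cite{KLT}.

Along the way we need a graded form of the inequality of~\cite{BLY}. It
holds without hypotheses on $M$, and it is proved in
Section~\ref{sec:Morse}.

\begin{theorem}
\label{thm:Morse}
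Let $\cF$ be a sutured Floer functor, and let $\s$ be a torsion $\SpinC$
structure on $M$. In any admissible Heegaard diagram for $M$, the number
of generators of degree $j\in\s$ is at least $\dim\cF_j(M)$, and the
number of generators in $\s$ is congruent to $\dim\cF(M,\s)$ modulo two.
\end{theorem}

\subsection{About the proof}

Our model is the uniqueness theorem of Eilenberg and
Steenrod~\cite{EilenbergSteenrod}. A nice Heegaard diagram, in the sense
of Sarkar and Wang~\cite{SarkarWang}, plays the role of a cell
decomposition. What is missing is the filtration by skeleta. We have no
chain complex to filter, so each skeleton must be a three-manifold, and
each attachment of cells must be a surgery.

A basepoint in a Heegaard diagram gives a filtration, as in~\cite{Links},
and filtrations of this kind can be realized by surgeries. They are
linear functions of the generators, however, while the Maslov grading is
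quadratic. We show that a diagram can be enlarged, without changing its
generators or the value of $\cF$, so that from filtration functions $A$
and $B$ we obtain new ones
$$A+B,\qquad\max(A,t),\qquad\min(A,t).$$
These operations generate all monotone Boolean functions. It follows that
any set of generators which is closed under positive domains can be split
off by a single surgery. This provides both the skeleta and the
individual cells. The incidence numbers are then computed on one bigon or
one rectangle.

Several ingredients are borrowed. The two exact triangles of
Section~\ref{sec:Spirals}, and the vanishing of one map for large
framings, follow Li and Ye~\cite{LiYeDiagrams}. The addition of
filtrations is a diagrammatic version of the mixed tangles of~\cite{BLY}.
Our two-sided cuts are bypass triangles, which Baldwin and Sivek derived
from surgery triangles in~\cite{Trefoil}. The appearance of a maximum
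inside a winding region is familiar from the filtration of a dual
knot~\cite{HeddenLevine}.

Section~\ref{sec:Algebra} contains the cellular homology argument in the
form we need. Section~\ref{sec:Diagrams} describes how to cut a curve in
a Heegaard diagram and how to add filtrations. Section~\ref{sec:Spirals}
derives a large surgery formula from the axioms, and uses it to produce
maxima and minima. Theorem~\ref{thm:Morse} is proved in
Section~\ref{sec:Morse}. Section~\ref{sec:Nice} treats nice diagrams, and
Section~\ref{sec:Uniqueness} completes the proofs of
Theorems~\ref{thm:Links} and~\ref{thm:Main}.

\vskip.2cm
\noindent{\bf Further remarks.}
The isomorphisms depend on choices, and we do not claim that they commute
with cobordism maps. We do not treat $\mathrm{HF}^{\pm}$, other
coefficient rings, or closed manifolds with $b_1>0$. Nor do we verify the
axioms for the gauge-theoretic sutured invariants; the main thing to be
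supplied there is the grading by $J(M)$.

\section{Algebraic preliminaries}
\label{sec:Algebra}

Let $X$ be a finite, non-empty, partially ordered set, with a degree
function $|\cdot|\colon X\to\Z$ such that $x>y$ implies $|x|>|y|$. Write
$x\to y$ if $x>y$ and $|x|=|y|+1$. Consider the upward closed sets
\begin{equation}
\label{eq:Family}
S_k=\{w : |w|\geq k\},\qquad U_x=\{w : w\geq x\},\qquad
V_x=\{w : w\not\leq x\},
\end{equation}
where $x\in X$ and $k$ runs from the smallest degree to the largest. We
regard these as an indexed family, so repetitions are kept.

A {\em state} $v$ assigns one of the symbols $-$, $\circ$, $+$ to each
member of the family. Let $X(v)$ consist of the elements which lie in all
the sets marked $+$ and in none of the sets marked $-$. We write $\circ$
for the state which marks every set with $\circ$.

\begin{defn}
A {\em cellular system} on $X$ is a collection of $\Z$-graded
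$\Field$-vector spaces $C(v)$, one for each state, with the following
structure.
\begin{enumerate}
\item[(C1)] For states $v_-,v_\circ,v_+$ which differ at a single index,
there is a long exact sequence
$$\cdots\to C_d(v_-)\to C_d(v_\circ)\to C_d(v_+)\to C_{d-1}(v_-)
\to\cdots.$$
Maps belonging to different indices commute.
\item[(C2)] $\dim C_d(v)$ is at most the number of elements of $X(v)$ of
degree $d$, and $\dim C(v)\equiv\#X(v)\pmod 2$.
\item[(C3)] If $X(v)=\{x,y\}$ with $x\to y$, then $C(v)=0$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:Cellular}
For any cellular system, $C(\circ)$ is isomorphic to the homology of the
complex with basis $X$ and differential $\partial x=\sum_{x\to y}y$.
\end{prop}

\begin{proof}
By (C2), $C(v)=0$ if $X(v)$ is empty, and $C(v)\cong\Field$ if $X(v)$ has
one element. In particular, a map in (C1) is an isomorphism whenever the
third state is empty.

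Let $v_k$ mark $S_j$ with $-$ for all $j>k$, and everything else with
$\circ$. Let $e_k$ be obtained from $v_k$ by marking $S_k$ with $+$. Then
$X(e_k)$ is the set $X_k$ of elements of degree $k$, so $C(e_k)$ is
supported in degree $k$. The states $v_{k-1},v_k,e_k$ fit into an exact
sequence. Just as for the skeleta of a cell complex, it follows that
$C(\circ)$ is the homology of the complex $\bigoplus_kC(e_k)$, whose
differential $d$ is the composite
$$C(e_k)\longrightarrow C(v_{k-1})\longrightarrow C(e_{k-1}).$$

For any of these states $u$, let $u^x$ be the result of marking $V_x$
with $-$, let $u_y$ be the result of marking $U_y$ with $+$, and let
$u^x_y$ be the result of doing both. Thus
$X(u^x_y)=X(u)\cap\{w: y\leq w\leq x\}$. There are maps
$i_x\colon C(u^x)\to C(u)$ and $p_y\colon C(u)\to C(u_y)$. By (C1) they
commute with $d$, and $p_yi_x$ factors as
$$C(u^x)\longrightarrow C(u^x_y)\longrightarrow C(u_y).$$

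Take $u=e_k$ and $x,y\in X_k$. The outer two groups are $\Field$. If
$x\neq y$ the middle group vanishes, and if $x=y$ both maps are
isomorphisms. Since $\dim C(e_k)\leq\#X_k$, the elements $i_x(1)$ form a
basis of $C(e_k)$, with dual basis $\{p_y\}$.

Now take $x\in X_k$ and $y\in X_{k-1}$. The matrix entry $p_y\,d\,i_x$
factors through
$$C((e_k)^x_y)\longrightarrow C((v_{k-1})^x_y)\longrightarrow
C((e_{k-1})^x_y).$$
If $x\not>y$, these groups vanish. If $x>y$, the first map is an
isomorphism, because $C((v_k)^x_y)=0$ by (C3). The other maps in the
factorization are isomorphisms because their third states are empty. So
the entry is non-zero, and over $\Field$ it equals $1$.
\end{proof}

\section{Heegaard diagrams}
\label{sec:Diagrams}

From now on, fix a sutured Floer functor $\cF$.

\subsection{Conventions}

A {\em diagram} is a balanced sutured Heegaard diagram
$\cH=(\Sigma,\alphas,\betas)$ with $\Sigma$ connected. A component of
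$\Sigma-\alphas-\betas$ is a {\em region}, and it is {\em exposed} if it
meets $\partial\Sigma$. Domains vanish on exposed regions. We write
$n_z(D)$ for the multiplicity of a domain $D$ at a point $z$, and
$\mu(D)$ for its Maslov index. The group of periodic domains is $H_2(M)$.
The diagram is {\em admissible} if every non-zero periodic domain takes
both signs.

A {\em class} of $\cH$ is a torsion $\SpinC$ structure $\s$ on the
manifold $M$ which it represents. We write $\cF(\cH,\s)$ for $\cF(M,\s)$,
and $X(\s)$ for the set of generators in $\s$. Two generators lie in the
same $\SpinC$ structure exactly when a domain joins them.

Let $\cH_z$ be the diagram obtained by {\em puncturing} at $z$, that is,
by removing a small disk around $z$. Attaching a band to $\partial\Sigma$
attaches a product one-handle to $M$. Puncturing an exposed region is a
special case of this.

\subsection{Gradings}
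\label{subsec:Gradings}

Huang and Ramos~\cite{HuangRamos} associate to each generator $x$ a
degree $\gr(x)\in J(M)$, by cancelling the critical points of a Morse
function along the flow lines through $x$. It has the following
properties.
\begin{enumerate}
\item[(G1)] If $D$ is a domain from $x$ to $y$, then
$\gr(x)=\gr(y)+\mu(D)$.
\item[(G2)] The degree of a generator is unchanged by Heegaard moves
through which it persists, and by attaching bands.
\item[(G3)] In a triple diagram for a two-handle cobordism, if a triangle
of index zero joins $x$ to $y$, then its $\SpinC$ structure relates
$\gr(x)$ to $\gr(y)$. We need this only for unions of embedded triangles.
\end{enumerate}
With this grading, $\SFH$ satisfies (A2). For the other axioms,
see~\cite{Cobordisms} for (A1), \cite{GrigsbyWehrli} for (A3),
\cite{Triangles} for (A4), and~\cite[Section~9]{Sutured} for (A5). The
papers~\cite{HuangRamos} and~\cite{Triangles} are written for closed
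manifolds. The parts we quote take place away from the basepoint, and
they apply with $\partial\Sigma$ in its place.

If a $\beta$-curve meets $\alphas$ in a single point, we can {\em cancel}
it: we compress $\Sigma$ along it, and erase the $\alpha$-curve through
that point. The same applies with $\alphas$ and $\betas$ interchanged.
Cancellations, band attachments and their inverses are called {\em
trivial moves}. By (A5) and (G2), they preserve the generators and $\cF$,
together with their gradings.

\begin{defn}
A class $\s$ of $\cH$ is {\em regular} if it satisfies the conclusion of
Theorem~\ref{thm:Morse}.
\end{defn}

\subsection{Cutting a curve}
\label{subsec:Cut}

Let $a$ and $b$ be points on a curve $\delta\in\betas$. Suppose that they
are joined to $\partial\Sigma$ by disjoint arcs which cross no curves,
and which leave $\delta$ on opposite sides. Attach a band to the ends of
these arcs. Push two fingers of $\delta$ along the arcs until they touch
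at a point $\theta$ of the band, and replace the tangency by a crossing.
This turns $\delta$ into two simple closed curves $\delta'$ and
$\delta''$, meeting once at $\theta$, of which $\delta$ is a resolution.
Each consists of one of the two arcs of $\delta-\{a,b\}$, closed up
through the band.

Replacing $\delta$ by $\delta'$ or $\delta''$ gives diagrams $\cH'$ and
$\cH''$, which we say are obtained by {\em cutting} $\delta$. The
generators of $\cH$ are the disjoint union of those of $\cH'$ and
$\cH''$. The boundary of a domain of $\cH'$ or $\cH''$ cannot run through
the band, so such a domain is also a domain of $\cH$. In particular,
cutting preserves admissibility. The cut is {\em two-sided} if the
regions on both sides of $\delta$ at $a$ are exposed.

Let $M$ be the manifold of $\cH$ with the band attached, and let $M'$ and
$M''$ be those of $\cH'$ and $\cH''$. They are fillings of a knot
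exterior $N$ along three slopes at distance one. We label the curves so
that the exact triangle runs $M'\to M\to M''\to M'$. This is the
configuration of~\cite[Section~9]{Properties}. The first two cobordisms
contain thin triangles of index zero, joining each generator to the
corresponding generator of the next diagram. Triangles for the third
cobordism have their corner at $\theta$ inside one of the two fingers.
Consequently:
\begin{equation}
\label{eq:Label}
\parbox{.8\textwidth}{for a domain from a generator of $\cH''$ to a
generator of $\cH'$, the multiplicities inside the two fingers add up to
$+1$.}
\end{equation}

We will use the following description of $\SpinC$ structures on a
two-handle cobordism between fillings of $N$. They form an affine space
over $H^2(N,\partial N)\cong H_1(N)$, and restriction to either end
divides by the filling slope.

\begin{lemma}
\label{lemma:Cut}
Let $\s$ be a class of $\cH$. Let $\cF'$ and $\cF''$ be the sums of the
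groups $\cF(\cH',\s')$ and $\cF(\cH'',\s'')$ over all $\s'$ and $\s''$
which agree with $\s$ on $N$.
\begin{enumerate}
\item These $\s'$ and $\s''$ are torsion, and their generators are
exactly those of $X(\s)$. There is an exact triangle
$$\cF'\longrightarrow\cF(\cH,\s)\longrightarrow\cF''\longrightarrow\cF'.$$
Each of the orbits $\s'$ and $\s''$ can be identified with $\s$ so that
generators keep their degrees and the first two maps have degree zero. In
particular, if all the $\s'$ and $\s''$ are regular, then so is $\s$.
\item If the cut is two-sided, then only one $\s'$ and one $\s''$ can
carry generators or homology. If this $\s'$ contains a generator, the
third map has degree $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The knot in $M$ crosses the new one-handle once. Hence $\s$ is the only
structure which comes from the original manifold and has the given
restriction to $N$. By (A5), the triangle of (A3) restricts to the stated
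one. The thin triangles give the assertion about generators.

No periodic domain involves $\delta'$ or $\delta''$. So $H_2(M')$ and
$H_2(M'')$ come from $N$, and $\s'$ and $\s''$ are torsion. The co-core
of the band meets $\delta'$ and $\delta''$ once and misses $\delta$.
Therefore a $\SpinC$ structure on either of the first two cobordisms is
determined by its ends. We use it to identify the orbits, and apply (A2)
and (G3). Exactness now gives the inequalities and the congruence
required for regularity.

Suppose that the cut is two-sided. On either side of $a$ there is then a
properly embedded arc which crosses $\delta$ once and crosses nothing
else. One of these arcs misses every curve of $\cH'$, and the other
misses every curve of $\cH''$. Thus each of $M'$ and $M''$ has a product
one-handle which the knot crosses once, and this singles out $\s'$ and
$\s''$. The arcs also show that $\delta'$ and $\delta''$ are independent
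in $H_1(N)$. So a unique $\ft$ on the third cobordism joins $\s''$ to
$\s'$.

To compute its degree, take $y\in X(\s')$. Isotope the $\alpha$-curves,
away from the two arcs, so that the point of $y$ on $\delta'$ slides
along the finger at $b$ to a position near $\theta$, and so that the
$\alpha$-arc through it cuts across this finger. This creates a generator
$x$ in $\s''$, and an embedded triangle from $x$ to $y$ with a corner at
$\theta$. By (G3), $\ft$ relates $\gr(x)$ to $\gr(y)$. In the diagram for
$M$ this triangle becomes a bigon, so $\gr(x)=\gr(y)+1$ by (G1).
\end{proof}

\subsection{Adding multiplicities}
\label{subsec:Sum}

Let $z_1$ and $z_2$ be points of $\Sigma-\alphas-\betas$. Join $z_1$ to
$\partial\Sigma$ by an arc missing $\betas$, and $z_2$ by an arc missing
$\alphas$. Attach a band to the ends of these arcs. Draw disks $\Delta_1$
and $\Delta_2$ in the band, in this order along it, overlapping in a
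lens. For $i=1,2$, attach a tube from $z_i$ to the part of $\Delta_i$
outside the lens.

We add four curves. Let $\alpha^1=\partial\Delta_1$ and
$\beta^2=\partial\Delta_2$. Let $\beta^1$ follow the first arc into the
band, cross $\alpha^1$ once, and return through the first tube. Define
$\alpha^2$ in the same way, using the second arc and the second tube.
Call the resulting diagram $\cH^+$, and let $z$ be a point in the lens.
We refer to this as the {\em sum move}.

\begin{lemma}
\label{lemma:Sum}
The sum move preserves $X(\s)$ and $\cF(\cH,\s)$, with their gradings,
for every class $\s$ of $\cH$. Periodic domains, and domains between
elements of $X(\s)$, correspond bijectively. They keep their
multiplicities on $\Sigma$, and they satisfy
$$n_z=n_{z_1}+n_{z_2}.$$
\end{lemma}

\begin{proof}
Pull $\Delta_1$ and $\Delta_2$ apart by an isotopy. Then $\alpha^1$ and
$\beta^2$ can be cancelled, which leaves $\cH$ with a band attached. The
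only generators destroyed by the isotopy are those which use a vertex of
the lens. The flow line through such a vertex crosses the co-core of the
product one-handle once, and no other flow line of the generator crosses
it. So the $\SpinC$ structure of such a generator does not come from
$\cH$. Finally, a domain $D$ extends by adding
$n_{z_1}(D)\,\Delta_1+n_{z_2}(D)\,\Delta_2$, with multiplicity
$n_{z_i}(D)$ on the $i$-th tube.
\end{proof}

In $\cH^+_z$ the lens is exposed. We can therefore cut $\beta^2$ at two
points close to a vertex of the lens, one on either side of it. One arc
runs into the lens, and the other runs to the edge of the band. We call
this the {\em lens cut}. One of the resulting curves meets the
$\alpha$-curves only at that vertex. The two fingers extend the regions
$\Delta_1-\Delta_2$ and $\Delta_2-\Delta_1$, and these become exposed
when either curve through $\theta$ is erased. Following the tubes, we see
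that {\em after the lens cut, in both of the resulting diagrams, the
points next to $z_1$ and $z_2$ are exposed}.

\section{Large surgeries}
\label{sec:Spirals}

A point $z\in\Sigma-\alphas-\betas$ is a {\em marker} if $n_z$ vanishes
on all periodic domains. A marker defines a function
$A_z\colon X(\s)\to\Z$, up to an additive constant, by
$$A_z(x)-A_z(y)=n_z(D),$$
where $D$ is any domain from $x$ to $y$.

\subsection{Spirals}
\label{subsec:Spirals}

Let $z$ be a marker, and write $A=A_z$. Puncture at $z$, let $Z$ be a
collar of the new boundary circle, and let $m$ be the core of $Z$. Choose
two arcs from the new circle to the old boundary, radial in $Z$, the
first missing $\alphas$ and the second missing $\betas$. Close each of
them up with a new band, to obtain curves $\alpha_0$ and $\lambda_0$. Let
$\lambda_n$ be the result of twisting $\lambda_0$ along $m$ a total of
$n$ times.

Let $\cH(n)$ be the diagram with curves $\alphas\cup\{\alpha_0\}$ and
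$\betas\cup\{\lambda_n\}$. Define $\cH(\infty)$ by using $m$ in place of
$\lambda_n$. Cancelling $m$ turns $\cH(\infty)$ into $\cH$ with a band
attached, so we may identify their generators and their groups. The
diagrams $\cH(n)$ represent the integer surgeries on a knot $K$ in the
manifold of $\cH(\infty)$.

The periodic domains of $\cH(n)$ are those of $\cH$. The manifolds of
$\cH(n)$ and $\cH_z$ have the same first homology, and in it $[m]$ has
infinite order, because $z$ is a marker.

Label the points of $\alpha_0\cap\lambda_n\cap Z$ by
$q_1,\dots,q_{|n|}$, moving in towards the puncture. The generators of
$\cH(n)$ are the $xq_i$, where $x$ is a generator of $\cH$, together with
the generators of $\cH(0)$. For $x,y\in X(\s)$, the $\SpinC$ structures
of $xq_i$ and $yq_j$ differ by a multiple of $[m]$. They agree exactly
when
\begin{equation}
\label{eq:Spiral}
i-j=\epsilon\,(A(x)-A(y)),
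\end{equation}
where the sign $\epsilon$ depends on the direction of twisting. We choose
conventions so that $\epsilon$ is the sign of $n$.

A domain from $xq_i$ to $yq_j$ agrees outside $Z$ with a domain from $x$
to $y$. Walk inward beside $\alpha_0$, on the side from which $\lambda_n$
approaches it. The multiplicity starts at $\epsilon(i-j)$ and ends at
zero. It changes by one each time we cross the arc of $\lambda_n$ between
$q_i$ and $q_j$. So at the point $z_k$ which we reach just after passing
$q_k$,
\begin{equation}
\label{eq:Max}
n_{z_k}=\epsilon\,\big(\max(i,k)-\max(j,k)\big).
\end{equation}
The points $z_k$ are markers for $\cH(n)$.

When $n\neq0$, there is a two-sided cut of $\lambda_n$, which we call the
{\em inner cut}. Here $a$ is in the middle of the second band, and $b$ is
just before $q_{|n|}$ and is joined radially to the puncture. The cut
produces a {\em short} curve, which meets the $\alpha$-curves only at
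$q_{|n|}$, and a {\em long} curve. Cancelling the short curve leaves
$\cH_z$ with bands attached. The long curve misses the inner half of the
second band, and deleting that half leaves $\cH(n-\epsilon)$. Thus, up to
trivial moves,
\begin{equation}
\label{eq:Inner}
\text{the inner cut splits $\cH(n)$ into $\cH(n-\epsilon)$ and $\cH_z$.}
\end{equation}
If $n\geq2$, the two-chain in $Z$ from $q_n$ to $q_{n-1}$ has
multiplicity $1$ in the finger at $b$, and $0$ in the finger at $a$.
By~\eqref{eq:Label}, the short curve is then $\delta''$.

\subsection{The surgery formula}

Suppose that $X(\s)\neq\emptyset$, and fix the additive constant in $A$.
We say that $c\in\{1,\dots,|n|\}$ is {\em good} if
\begin{itemize}
\item the generators $xq_{c+\epsilon A(x)}$, for $x\in X(\s)$, exist and
are all the generators in a class $\s_c$ of $\cH(n)$; and
\item $\cF(\cH(n),\s_c)\cong\cF(\cH,\s)$, compatibly with an
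identification of $\s_c$ with $\s$ under which corresponding generators
have the same degree.
\end{itemize}

\begin{prop}
\label{prop:Surgery}
Let $z$ be a marker, and suppose that every class of $\cH_z$ is regular.
Then every class $\s$ of $\cH$ is regular. If $X(\s)\neq\emptyset$, the
number of $c\in\{1,\dots,|n|\}$ which are not good is bounded
independently of $n$.
\end{prop}

Let $M$ be the manifold of $\cH(\infty)$. Let $W_f$ be the cobordism from
$M$ to its $f$-surgery $M_f$ along $K$, and let $\overline W_f$ be the
same manifold with the opposite orientation, viewed as a cobordism from
$M_f$ to $M$. A structure on $M_f$ {\em lies over} $\s$ if it agrees with
$\s$ on the exterior of $K$.

Since $H_2(M_f)$ comes from this exterior, the structures over $\s$ are
torsion. They form a free orbit of $[m]$. Restriction identifies them
with the set $T_f$ of structures on $W_f$ which extend $\s$. Let
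$\cF(M_f|\s)$ be the sum of their groups, and let $d=\dim\cF(M,\s)$. For
$\ft\in T_f$, put
$$g_{f,\ft}=\cF(W_f,\ft),\qquad h_{f,\ft}=\cF(\overline W_f,\ft).$$

\begin{lemma}
\label{lemma:Large}
We have $\dim\cF(M_f|\s)=d\,|f|+O(1)$. As $f\to+\infty$, at least
$f-O(1)$ of the maps $h_{f,\ft}$ are isomorphisms. As $f\to-\infty$, at
least $|f|-O(1)$ of the maps $g_{f,\ft}$ are isomorphisms.
\end{lemma}

\begin{proof}
The knot $K$ crosses a product one-handle of $M$ once, namely the one
given by the second band. So (A3) restricts to an exact triangle
$$\cF(M,\s)\xrightarrow{\ \sum g_{f,\ft}\ }\cF(M_f|\s)\longrightarrow
\cF(M_{f+1}|\s)\xrightarrow{\ \sum h_{f+1,\ft}\ }\cF(M,\s).$$
Let $V_f$ be the middle cobordism. Blowing down a $(-1)$-framed meridian
gives
$$W_f\cup V_f\cong W_{f+1}\#\CPbar,\qquad
V_f\cup\overline W_{f+1}\cong\overline W_f\#\CPbar.$$
A $\SpinC$ structure on either composite is determined by its
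restrictions to the two pieces, because the second homology of the middle
level comes from the exterior of $K$. The exceptional sphere meets $W_f$
in the first case, and $\overline W_{f+1}$ in the second, in the co-core
of the handle attached along $K$. Hence the two choices of $\mathfrak e$
in (A4) restrict there to consecutive elements of $T_f$, respectively
$T_{f+1}$. Applying (A1) and (A4) $k$ times, we find:
\begin{enumerate}
\item[(i)] each $g_{f+k,\ft}$ has the form $\phi\circ g_{f,\ft'}$, for
every $\ft'$ in an interval of $k+1$ elements of $T_f$;
\item[(ii)] each $h_{f,\ft}$ has the form $h_{f+k,\ft'}\circ\phi$, for
every $\ft'$ in an interval of $k+1$ elements of $T_{f+k}$.
\end{enumerate}
In both cases, translating $\ft$ translates the interval by the same
amount.

Only finitely many $g_{0,\ft'}$ are non-zero. By (i), all the $g_{f,\ft}$
vanish when $f$ is large. The triangle is then a short exact sequence,
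which gives the dimension formula for $f>0$. It also shows that, for some
$f_0$, the images of finitely many $h_{f_0,\ft}$ span $\cF(M,\s)$. The
corresponding intervals in (ii) have $k-O(1)$ elements $\ft'$ in common,
and for each of these $h_{f_0+k,\ft'}$ is onto. By the dimension formula,
all but a bounded number of these surjections are isomorphisms.

The other case is dual. By (ii), all the $h_{f,\ft}$ vanish when $f$ is
very negative. This gives the dimension formula for $f<0$, and shows that
for some $f_0$ the kernels of finitely many $g_{f_0,\ft}$ intersect
trivially. By (i), $k-O(1)$ of the maps $g_{f_0-k,\ft'}$ are injective.
All but a bounded number of these are isomorphisms.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:Surgery}.}
In this proof, ``almost all'' means all but a number bounded
independently of $n$.

All but finitely many classes of $\cH(0)$ have neither generators nor
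homology, and so are regular. By~\eqref{eq:Inner} and
Lemma~\ref{lemma:Cut}, $\cH(n)$ has no more irregular classes than
$\cH(n-\epsilon)$. So almost all classes of $\cH(n)$ are regular. In
particular, almost all classes with non-zero homology contain generators.

If $X(\s)=\emptyset$, the only generators over $\s$ are generators of
$\cH(0)$. Then almost all classes over $\s$ have zero homology, and
Lemma~\ref{lemma:Large} gives $d=0$, as required.

Suppose that $X(\s)\neq\emptyset$. By~\eqref{eq:Spiral}, almost all $c$
satisfy the first condition for goodness, and these $\s_c$ account for
almost all classes over $\s$ which contain generators. If $d>0$, the
classes provided by Lemma~\ref{lemma:Large} have non-zero homology, so
almost all of them are among the $\s_c$. If $d=0$, the dimension formula
shows that almost all $\s_c$ have zero homology. In either case, for
almost all $c$, the group $\cF(\cH(n),\s_c)$ is identified with
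$\cF(\cH,\s)$ by $h_{f,\ft}$ when $f\gg0$, and by $g_{f,\ft}$ when
$f\ll0$.

The winding region contains small triangles which join each $xq_i$ to
$x$. They lie in $\overline W_f$ when $f\gg0$ and in $W_f$ when $f\ll0$;
see~\cite[Section~4]{Knots}. Since $\ft$ is determined by its ends, it is
the structure represented by these triangles. By (A2) and (G3), $c$ is
good. Finally, choosing a good $c$ for which $\s_c$ is regular, we see
that $\s$ is regular.
\qed

\section{Morse inequalities}
\label{sec:Morse}

\noindent{\bf Proof of Theorem~\ref{thm:Morse}.}
We must show that every class of an admissible diagram is regular.

Suppose first that every region is exposed. We can then cut a
$\beta$-curve anywhere, and all regions remain exposed. By
Lemma~\ref{lemma:Cut}, we may assume that each $\beta$-curve contains at
most one intersection point. Suppose some curve of either kind contains
none. Then there are no generators. That curve lies in $R_+$ or $R_-$ and
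bounds a disk in $M$. It is essential there, since a properly embedded
arc crosses it once. So $\cF(M)=0$ by (A5). In the remaining case each
curve contains exactly one intersection point. Trivial moves then reduce
the diagram to a disk, and (A5) applies again.

Suppose next that there are no periodic domains. Then every point is a
marker. The claim follows from Proposition~\ref{prop:Surgery}, by
induction on the number of regions which are not exposed.

In general, we use induction on the rank of the group of periodic
domains. By admissibility and Stiemke's lemma, there are positive integer
weights on the regions which annihilate all periodic domains. In other
words, there are points $z_1,\dots,z_k$, at least one in each region, for
which $\sum n_{z_i}$ vanishes on periodic domains. Order them so that
$n_{z_1}$ alone does not. Using sum moves, replace $z_2,\dots,z_k$ by a
single point, and then add this point to $z_1$. We obtain an admissible
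diagram $\cH^+$ with a marker $z$.

Apply the lens cut to $\cH^+_z$. In both resulting diagrams a point next
to $z_1$ is exposed, so the rank of the group of periodic domains has
dropped. By induction and Lemma~\ref{lemma:Cut}, every class of $\cH^+_z$
is regular. Proposition~\ref{prop:Surgery} and Lemma~\ref{lemma:Sum} give
the same conclusion for $\cH^+$, and hence for $\cH$.
\qed
\vskip.2cm

From here on, all diagrams are admissible. Thus the hypothesis of
Proposition~\ref{prop:Surgery} always holds, and a class without
generators has no homology. In particular, if all of $X(\s)$ lies on one
side of a cut, then passing to that side does not change $\cF$. For
example, if no generator in $\s_c$ uses $q_n$, where $n>0$, we can {\em
shorten} $\cH(n)$ to $\cH(n-1)$.

\begin{prop}
\label{prop:Puncture}
Let $\s$ be a class with $X(\s)\neq\emptyset$. Let $z_1,\dots,z_k$ be
points for which $\sum n_{z_i}$ vanishes on every domain between elements
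of $X(\s)$, and let $\cH^\circ$ be obtained by puncturing at all of them.
Then
$$\dim\cF(\cH,\s)=\sum_{\s^\circ}\dim\cF(\cH^\circ,\s^\circ),$$
where the sum is over the classes of $\cH^\circ$ which meet $X(\s)$.
\end{prop}

\begin{proof}
If $k=1$, then $z_1$ is a marker with $A=0$. Choose $n>0$ and a good $c$.
Every generator in $\s_c$ uses $q_c$. Shorten the spiral to $\cH(c)$, and
apply the inner cut once more. This time all the generators lie on the
side of $\cH_{z_1}$, which proves the claim.

If $k>1$, it suffices to prove the formula with $\cH_{z_1}$ in place of
$\cH^\circ$. Indeed, we can then apply induction to each class of
$\cH_{z_1}$. Using sum moves, replace $z_2,\dots,z_k$ by a single point,
and add this point to a point next to $z_1$. The result is a marker $z$
whose function is constant. By the case $k=1$, we may puncture at $z$.
Now apply the lens cut. No element of $X(\s)$ uses a vertex of the lens,
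so all of $X(\s)$ lies in one of the two resulting diagrams. Hence
$\dim\cF(\cH,\s)$ is the total dimension of the classes of that diagram
which meet $X(\s)$.

The same moves apply to each class of $\cH_{z_1}$ which meets $X(\s)$.
The two final diagrams differ only by a puncture at $z_1$. Since $z_1$ is
now exposed, this is a trivial move.
\end{proof}

\section{Nice diagrams}
\label{sec:Nice}

Let $M$ satisfy the hypotheses of Theorem~\ref{thm:Main}. For each
boundary component $C$ we have
$\langle c_1(\s),[C]\rangle=\pm(\chi(R_+\cap C)-\chi(R_-\cap C))=0$. So
every $\SpinC$ structure on $M$ is torsion.

A diagram is {\em nice} if every region which is not exposed is a bigon
or a rectangle. We use the following results of Sarkar and
Wang~\cite{SarkarWang}. For the sutured case see~\cite[Sections~6
and~7]{Decomp}, and for the combinatorial form of the second statement
see~\cite[Section~6]{OSS}.
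\begin{itemize}
\item An admissible diagram can be made nice and admissible by isotopies,
and handleslides among the $\beta$-curves.
\item In a nice diagram, a non-negative domain of index one is an empty
embedded bigon or rectangle. Counting these domains gives a complex whose
homology is $\SFH$.
\end{itemize}

\subsection{The partial order}

By a {\em real domain} we mean the sum of a domain and a real linear
combination of periodic domains.

\begin{lemma}
\label{lemma:Nice}
There is a nice admissible diagram for $M$ with the following properties.
Every non-negative real domain from $x$ to $y$ is a convex combination of
non-negative domains from $x$ to $y$. If $\gr(x)=\gr(y)+1$, there is at
most one non-negative real domain from $x$ to $y$.
\end{lemma}

\begin{proof}
Each component $E$ of $\Sigma-\alphas$ or $\Sigma-\betas$ corresponds to
a component of $R_-$ or $R_+$, and so to a component $C(E)$ of
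$\partial M$. By hypothesis, the periodic domains are the chains
$$P_u=\sum_{E\subset\Sigma-\alphas}u(C(E))\,E
-\sum_{E\subset\Sigma-\betas}u(C(E))\,E,$$
where $u$ is an integer-valued function on the components of
$\partial M$. For an integral domain $D$, the condition $D+P_u\geq0$ is
therefore a system of inequalities $u(C)-u(C')\geq r$ with $r\in\Z$. If
$u$ is a real solution, then $\lfloor u+\tau\rfloor$ is an integer
solution for each $\tau\in[0,1)$. The average of these over $\tau$ is
$u$. This proves the first property, for any diagram.

For the second, start with any diagram. For each $\alpha$-curve, perform
the following move twice. Attach a small tube with one foot on each side
of the curve. Add its belt circle to $\alphas$, and add to $\betas$ a
curve which runs over the tube and back across the old curve. This is the
inverse of a cancellation. Afterwards, two distinct components of
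$\Sigma-\alphas$ which share one curve share at least three. So the
boundary of every non-zero $P_u$ involves at least three $\alpha$-curves.
This remains true when we make the diagram admissible and nice.

Suppose that $\gr(x)=\gr(y)+1$. Any two non-negative domains from $x$ to
$y$ are bigons or rectangles. Their boundaries involve only the
$\alpha$-curves on which $x$ and $y$ differ, and there are at most two of
these. So their difference is zero. The first property extends this
uniqueness to real domains.
\end{proof}

Fix such a diagram $\cH$ and a class $\s$, and put $X=X(\s)$. Identify
the orbit $\s$ with $\Z$, and write $|x|=\gr(x)$. Declare $x\geq y$ if
there is a non-negative domain from $x$ to $y$. When $x\neq y$, such a
domain has positive index, by niceness and Lipshitz's formula
$\mu=e+n_x+n_y$~\cite{Lipshitz}. So $X$ is as in
Section~\ref{sec:Algebra}. The relation $x\to y$ means that there is an
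empty bigon or rectangle $R$ from $x$ to $y$, and this $R$ is unique.
Thus the complex of Proposition~\ref{prop:Cellular} computes
$\SFH(M,\s)$.

\begin{lemma}
\label{lemma:Farkas}
\begin{enumerate}
\item There is a finite set $\mathcal A$ of sums
$n_{z_1}+\dots+n_{z_k}$, each vanishing on periodic domains, such that
$x\geq y$ if and only if $A(x)\geq A(y)$ for all $A\in\mathcal A$. Here a
sum is regarded as a function on $X$, just as for a marker.
\item For each $R$ as above, there are positive integer weights on the
regions outside $R$ which annihilate all periodic domains.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\not\geq y$, then by Lemma~\ref{lemma:Nice} there is no non-negative
real domain from $x$ to $y$. Farkas' lemma gives non-negative integer
weights which annihilate periodic domains and are negative on the domains
from $x$ to $y$. Take one such sum for each pair. This proves (1).

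Let $P$ be a real periodic domain which is non-negative outside $R$. Then
$R+\tau P\geq0$ for small $\tau>0$, so $P=0$ by uniqueness. Now (2)
follows from Stiemke's lemma.
\end{proof}

\subsection{A model calculation}

For $x\to y$, with domain $R$, let $\cH_R$ be obtained from $\cH$ by
puncturing every region outside $R$.

\begin{lemma}
\label{lemma:Model}
The generators $x$ and $y$ are the only ones in their class $\s_R$ of
$\cH_R$, and $\cF(\cH_R,\s_R)=0$.
\end{lemma}

\begin{proof}
Let $D$ be a domain from $x$ to $w$ supported in $R$, and let $p$ be a
point of $w$ which is not in $x$. The $\alpha$-boundary of $D$ lies in
$\alphas\cap R$, and its own boundary is $w-x$. So the component of
$\alphas\cap R$ through $p$ contains a point of $x$. Since $R$ is empty,
this component is a side of $R$. The same holds for $\betas$. Hence $p$
is a corner, and $w=y$.

Each $\beta$-curve contains one point of $x$. If this point is a corner
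of $R$, consider the side of $R$ on that curve, slightly extended.
Otherwise, consider a short arc around the point. At both ends of this
arc, the regions on both sides are exposed. Cut the curve there, and keep
the part which contains the arc. Both $x$ and $y$ lie on this side of the
cut, so $\cF$ is unchanged.

After doing this to every $\beta$-curve, the curves through the corners
of $R$ meet $\alphas$ only along the sides of $R$, and no $\beta$-curve
enters the interior of $R$. If $R$ is a bigon, push its $\beta$-side
across it. If $R$ is a rectangle, slide one of its $\beta$-curves over
the other along an $\alpha$-side, and push the result across $R$. In both
cases we obtain a $\beta$-curve which misses $\alphas$ and crosses the
co-core of a band once. Hence $R_-$ is compressible, and (A5) applies.
\end{proof}

\section{Uniqueness}
\label{sec:Uniqueness}

We keep the diagram $\cH$ and the class $\s$ of Section~\ref{sec:Nice},
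and we assume that $X\neq\emptyset$.

\subsection{Realizing the upward closed sets}

We will enlarge $\cH$ by a sequence of sum moves and spirals. At each
spiral we pass to the class $\s_c$ for some good $c$, and we may then
shorten the spiral. Call the result an {\em enlargement}. By
Lemma~\ref{lemma:Sum} and Proposition~\ref{prop:Surgery}, an enlargement
is admissible, and its distinguished class has the same generators $X$,
the same degrees, and the same graded group $\cF$ as $\s$. Domains keep
their old multiplicities. In particular, a marker keeps its function, and
it can be used again by taking a nearby point.

We perform each move simultaneously on the finitely many diagrams
$\cH_R$, choosing all arcs to miss their punctures. A marker for $\cH$ is
also a marker for $\cH_R$. By Proposition~\ref{prop:Surgery}, when $|n|$
is large we can choose $c$ to be good for all of these diagrams at once,
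and as far from $1$ and $|n|$ as we like. We require this of an
enlargement. So Lemma~\ref{lemma:Model} continues to hold for the
enlarged $\cH_R$.

\begin{prop}
\label{prop:Realize}
There is an enlargement $\cH^\sharp$ with disjoint two-sided cuts on
distinct curves $\delta_U$, one for each member $U$ of the
family~\eqref{eq:Family}, such that an element of $X$ has its point on
$\delta''_U$ if and only if it belongs to $U$.
\end{prop}

\begin{proof}
Suppose that $A$ and $B$ are functions of markers in some enlargement,
and let $t\in\Z$. The sum move produces a marker with function $A+B$.
Next, form a spiral for $A$. If $n>0$, the generator $x$ uses
$q_{c+A(x)}$. By~\eqref{eq:Max}, the marker $z_{c+t}$ has function
$\max(A,t)$. If $n<0$, the generator $x$ uses $q_{c-A(x)}$, and the
marker $z_{c-t}$ has function $\min(A,t)$. We may add constants freely,
and an exposed point gives the zero function.

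Sum moves realize all the functions in $\mathcal A$. By
Lemma~\ref{lemma:Farkas}, the function
$$b_x(w)=\min\Big(1,\ \sum_{A\in\mathcal A}
\max\big(A(w)-A(x),\,0\big)\Big)$$
equals $1$ if $w\not\leq x$, and $0$ otherwise. If $U$ is upward closed,
then $w\in U$ exactly when $w\not\leq x$ for every $x\notin U$. So the
indicator function of $U$ is
$$\max\Big(0,\ 1-\#(X-U)+\sum_{x\notin U}b_x\Big).$$
Thus some enlargement has distinct markers $z_U$ whose functions are the
indicators of the sets $U$.

Now form a spiral with $n>0$ at each $z_U$ in turn, and shorten it to
length $c+1$. We choose the arcs for each of these spirals to avoid the
annuli and bands of the others. This is possible because removing a disk,
together with an arc joining it to $\partial\Sigma$, does not disconnect
a component of $\Sigma-\alphas$ or $\Sigma-\betas$. Let $\delta_U$ be the
new $\beta$-curve, with its inner cut. The elements of $U$ use the
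innermost point $q_{c+1}$, and the other elements use $q_c$. We saw in
Subsection~\ref{subsec:Spirals} that the innermost point lies on
$\delta''_U$.
\end{proof}

\subsection{The cellular system}
\ \vskip.2cm

\noindent{\bf Proof of Theorem~\ref{thm:Main}.}
We treat one class $\s$ at a time. If $X(\s)=\emptyset$, both groups
vanish, by Theorem~\ref{thm:Morse}. Otherwise, take $\cH^\sharp$ as in
Proposition~\ref{prop:Realize}, and attach the bands for all the cuts.

Given a state $v$, let $\cH^\sharp(v)$ be the diagram which uses
$\delta'_U$, $\delta_U$ or $\delta''_U$ according to whether $v$ marks
$U$ with $-$, $\circ$ or $+$. The elements of $X$ which survive in this
diagram are those of $X(v)$. If $X(v)$ is non-empty, then by repeated use
of Lemma~\ref{lemma:Cut} it is the set of all generators in a single
class. Let $C(v)$ be the value of $\cF$ on this class, graded so that $x$
has degree $|x|$. If $X(v)$ is empty, let $C(v)=0$. Then
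$C(\circ)\cong\cF(M,\s)$. We claim that $C$ is a cellular system.

The exact sequences in (C1), with the correct degrees, are given by
Lemma~\ref{lemma:Cut}. Here we use Theorem~\ref{thm:Morse} to see that a
term without generators is indeed zero. The cobordisms for two different
indices are handle attachments along disjoint knots. Composing them in
either order gives the same cobordism, so the maps commute by (A1).
Property (C2) is Theorem~\ref{thm:Morse}.

For (C3), suppose that $X(v)=\{x,y\}$ and $x\to y$, with domain $R$. On
the original surface, each domain of $\cH^\sharp(v)$ between these
generators agrees with $0$ or $\pm R$, plus a periodic domain. The
weights of Lemma~\ref{lemma:Farkas}(2) vanish on all such domains. By
Proposition~\ref{prop:Puncture}, we may therefore introduce the punctures
of $\cH_R$ without changing the dimension. Repeated punctures in one
region are trivial moves.

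The diagram we obtain is the result of making the cuts prescribed by $v$
in the enlargement of $\cH_R$. In that enlargement, the class of $x$
consists of $x$ and $y$ alone, and it has zero homology, by
Lemma~\ref{lemma:Model}. At each cut, both $x$ and $y$ lie on the side
which is kept. So the homology remains zero, and $C(v)=0$.

By Proposition~\ref{prop:Cellular}, $\cF(M,\s)$ is isomorphic, as a
graded vector space, to the homology of the complex which counts empty
bigons and rectangles in $\cH$. This is $\SFH(M,\s)$.
\qed
\vskip.2cm

\noindent{\bf Proof of Theorem~\ref{thm:Links}.}
Since $Y$ is a rational homology sphere, the second homology of $Y(L)$
and of $Y(1)$ is generated by boundary components. On each boundary
component, $R_+$ and $R_-$ are both annuli or both disks. So
Theorem~\ref{thm:Main} applies. Finally, $\SFH(Y(L))\cong\HFLa(Y,L)$ and
$\SFH(Y(1))\cong\HFa(Y)$, by~\cite[Section~9]{Sutured}.
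\qed

\end{document}
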